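\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\G}{\Gamma}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Null}{\mathrm{Null}}

\title{Homological questions in (relatively) hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize\begin{center}
{\bf Abstract.} We solve systems of equations and inequations with prescribed effect on homology, in all degrees at least two, in torsion-free hyperbolic groups. The same holds for relative homology in torsion-free relatively hyperbolic groups whose parabolic subgroups have decidable existential theories. It follows that, in every dimension, one can compute the set of degrees of maps from an arbitrary closed oriented manifold to a closed oriented negatively curved manifold, and the integral simplicial volume of the latter.
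\end{center}}

\bigskip

A solution to a system of equations in a group $\G$ can be viewed as a map from a finite complex to the classifying space $B\G$. In topology one usually wants such a map to have a prescribed effect on homology. The oldest example is the problem of the degree: given closed oriented manifolds $M$ and $W$ of the same dimension, which integers are degrees of maps $M\to W$?

If $W$ is negatively curved, only finitely many degrees occur, because the simplicial volume of $W$ is positive \cite{Gr}. I.~Mineyev \cite{Mi} extended this positivity to all non-zero real homology classes of degree at least two in hyperbolic groups; see \cite{Fr} for relatively hyperbolic groups. However, a bound on the degree does not say which values are attained. There may be infinitely many homotopy classes of maps, so enumerating them never rules out a value. Moreover $\pi_1M$ can be any finitely presented group as soon as $\dim M\geq4$.

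Without homological requirements, much is known. After G.~Makanin's work on free groups \cite{Ma}, E.~Rips and Z.~Sela \cite{RS} decided the solvability of equations in torsion-free hyperbolic groups. F.~Dahmani \cite{D1} added inequations, and treated torsion-free relatively hyperbolic groups. Dahmani and V.~Guirardel \cite{DG} treated hyperbolic groups with torsion. The closest result to ours is H.~Liang's solution of equations in central extensions of hyperbolic groups \cite{Li}, where canonical representatives are used to control a cohomology class of degree two. On the other hand, L.~Ciobanu and A.~Garreta \cite{CG} proved that requirements on the first homology lead to undecidable problems.

We deal here with all degrees at least two simultaneously. Let $\G$ be a group with subgroups $\cP=\{P_1,\dots,P_q\}$, where $q=0$ is allowed. Let $K$ be a finite simplicial complex with disjoint, possibly empty, subcomplexes $L_1,\dots,L_q$, whose union is $L$. A \emph{labeling} $h$ assigns $h_{ab}\in\G$ to each oriented edge $ab$ of $K$, so that
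\[
h_{ba}=h_{ab}^{-1},\qquad h_{ab}h_{bc}h_{ca}=1\ \text{ on each triangle},\qquad h_{ab}\in P_k\ \text{ on }L_k .
\]
It defines a map $K\to B\G$ sending $L_k$ to $BP_k$, and up to homotopy every such map is obtained in this way. Let $\Sigma$ be a finite system of equations and inequations with parameters in $\G$, whose unknowns include the edges of $K$. A \emph{$\Sigma$-labeling} is a labeling that extends to a solution of $\Sigma$.

\begin{theo}\label{main}
Let $\G$ be a finitely generated torsion-free group, hyperbolic relative to a finite family $\cP$ of subgroups that have decidable existential theories with parameters. There is an algorithm that, given $K,L_1,\dots,L_q$ and $\Sigma$, produces a finite list of $\Sigma$-labelings with the following property. For every $\Sigma$-labeling, there is one in the list that induces the same maps
\[
H_j(K,L;A)\to H_j(\G,\cP;A)\qquad\text{and}\qquad H^j(\G,\cP;A)\to H^j(K,L;A)
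\]
for all $j\geq2$ and all abelian groups $A$.

In particular this holds, with absolute homology, for every torsion-free hyperbolic group.
\end{theo}

The main theorem of \cite{D1} amounts to deciding whether this list is empty.

Call a closed, connected, oriented, triangulated manifold of dimension at least two \emph{admissible} if it is aspherical, and its fundamental group is hyperbolic relative to a finite, possibly empty, family of infinite index subgroups with decidable existential theories. Negatively curved manifolds are admissible. So are non-flat non-positively curved manifolds with isolated flats, by \cite{HK} and \cite[Lemma 5.4]{D1}.

\begin{coro}\label{degree}
Let $W$ be an admissible manifold, or the compact core of an oriented finite volume hyperbolic manifold, or a product of admissible manifolds and circles. There is an algorithm that, given a compact connected oriented triangulated manifold $M$ with $\dim M=\dim W$, computes the set of degrees of maps $(M,\partial M)\to(W,\partial W)$.
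\end{coro}

The output is a finite set, except for products with a circle factor, where it is a finite union of subgroups of $\Z$. One can therefore decide whether $M$ dominates $W$, and whether it does so with degree one.

The integral simplicial volume of a closed oriented manifold is the least number of singular simplices, counted with multiplicity, in an integral fundamental cycle. C.~L\"oh showed that it is not computable in general \cite{Lo}.

\begin{coro}\label{volume}
The integral simplicial volume of an admissible manifold can be computed from a triangulation and the data listed below. If the fundamental group is hyperbolic, the triangulation is enough.
\end{coro}

Both restrictions on the homology in Theorem \ref{main} are needed. Besides degree one, absolute homology in degree two also gives an undecidable problem, already for $\Z^2*\Z$ (Proposition \ref{sharp}).

The proof builds on \cite{D1}, from which we take the lifting of solutions to a free product, and the treatment of inequations there. A lifted triangle bounds a bounded number of short discs. The new point is that the relative positions of these discs, in so far as they matter for homology, can be prescribed by finitely many equations in the free product. This has to be checked only on tetrahedra, where we use covers of graphs in the manner of Stallings \cite{St}. The idea that a simplex in a hyperbolic group contributes to homology only through a bounded part is behind \cite{Mi} and \cite{BFS}.

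As in \cite{D1}, computability is understood with the following data given: a presentation of $\G$, presentations of the $P_k$ as subgroups, a hyperbolicity constant of the coned-off graph, the lists of its simple loops of each length up to translation, and algorithms for the existential theories of the $P_k$. If $\G$ is hyperbolic, or has abelian parabolic subgroups, these data can be found from a presentation \cite{Pa,D2}. In these cases the group, or the admissible manifold, may be part of the input. We do not treat groups with torsion, nor general nilpotent parabolic subgroups, and we give no bound on the running time.

\section{Homological Ideas}

\subsection{Formalities about systems.}\label{formal}

We order the vertices of $K$, and write every simplex in increasing order. For a simplex $\sigma$, we denote by $\sigma_i$ the face obtained by omitting the vertex of index $i\geq 0$.

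The edges $ab$ with $a<b$ are among the unknowns of $\Sigma$. We add to $\Sigma$ the equation $h_{ab}h_{bc}h_{ac}^{-1}=1$ for each triangle $abc$. After introducing new unknowns, we may assume that each equation is a word of length three in the unknowns, their inverses and the parameters. We may also assume that each inequation is $\omega\neq1$, for an unknown $\omega$ that is not an edge of $L$. From now on, a \emph{solution} of $\Sigma$ is required to send the edges of $L_k$ into $P_k$.

\subsection{Hyperbolic groups.}

This paragraph is informal, and is not used later. Let $\G=F/N$ be a torsion-free hyperbolic group, with $F$ free. By \cite{RS}, a labeling lifts to $F$ in such a way that the word around each triangle is a product $\prod u_dr_du_d^{-1}$ of boundedly many conjugates of short elements $r_d\in N$. There are finitely many choices for the $r_d$, and each choice gives a system of equations in $F$. By Hopf's formula, the image of a $2$-cycle of $K$ depends only on the $r_d$. This settles degree two.

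The image of a $3$-cycle also depends on how the discs $r_d$ on the four faces of a tetrahedron are placed with respect to each other. To prescribe this, we must require that certain words in the unknowns, including the $u_d$, belong to $N$. Such a requirement is neither an equation nor a rational constraint in $F$. Nor can we add it to the system in $\G$ and lift again, since the discs would then move.

We will show that these words are themselves products of boundedly many conjugates of short elements of $N$. This can be expressed by equations in $F$. Simplices of higher dimension then need no further condition.

\section{Relative hyperbolicity, and small loops in the coned-off graph}

\subsection{The coned-off graph and its universal cover.}

Let $S$ be a finite generating set of $\G$ with $S\cap S^{-1}=\emptyset$. The coned-off graph $X$ has a vertex for each element of $\G$, and a \emph{cone vertex} for each coset $gP_k$. Its edges join $g$ to $gs$ for $s\in S$, and $g$ to the vertex of $gP_k$ for each $k$. A \emph{circuit} is a non-constant embedded closed path. Relative hyperbolicity means that $X$ is hyperbolic and \emph{fine}: each edge lies on finitely many circuits of each length \cite{Bo}.

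Let $\tG=F_S*P_1*\dots*P_q$. We write $w\mapsto\bar w$ for the natural map $\tG\to\G$, and $N$ for its kernel. The construction of $X$, applied to $\tG$, gives a tree $T$. The group $N$ acts freely on $T$, with quotient $X$.

For $w\in\tG$, let $|w|=d_T(1,w)$. Let $\fp(w)$ be the projection to $X$ of the geodesic from $1$ to $w$, and let $[w]$ be the $1$-chain defined by this path. If a path of $X$ has a lift going from $x\in\tG$ to $y\in\tG$, its \emph{label} is $x^{-1}y$. Labels are multiplicative, and invariant under translation and homotopy. The $1$-chain of a path starting at $g$ with label $w$ is $g[w]$.

Cone vertices are never adjacent, so every non-constant closed path contains a vertex in $\G$. Hence, if $\alpha$ starts at $1$ and $\beta$ is closed, the label of $\alpha\beta\alpha^{-1}$ is conjugate to an element of $N$ that is no longer than $\beta$.

\subsection{Small elements.}

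Let $B$ be a positive integer. An element is \emph{$B$-small} if it is a product of at most $B$ conjugates, in $\tG$, of elements of $N$ of length at most $B$. This is invariant under inversion and conjugation, and the product of a $B$-small and a $B'$-small element is $(B+B')$-small.

\paragraph{Erasing loops.}
Let $\gamma$ be a closed path in a simplicial graph. Follow $\gamma$, and each time the path retained so far meets itself, erase the closed part just created. This part is either a backtrack or a circuit. Thus $\gamma$ is homotopic, with fixed base point, to a product $\prod_i\alpha_i\beta_i\alpha_i^{-1}$, in which the $\beta_i$ are circuits. Viewing $\gamma$ as a sequence of edges, the $\beta_i$ are disjoint subsequences, and each $\alpha_i$ is a subsequence. We call $\alpha_i$ the \emph{stem} of $\beta_i$. As a $1$-chain, $\gamma=\sum\beta_i$.

Let $\cR_B$ be the set of labels of the circuits of $X$ based at $1$, of length at most $B$. It is finite by fineness, and computable. Let $\Null_B(x)$ be the condition
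\[
\exists\, y_1,\dots,y_{B^2}\in\tG,\quad\exists\, r_1,\dots,r_{B^2}\in\cR_B\cup\{1\},\qquad x=\prod_i y_ir_iy_i^{-1}.
\]
It is a finite disjunction of equations in $\tG$, with auxiliary unknowns $y_i$.

\begin{lemma}\label{null}
If $x$ is $B$-small, then $\Null_B(x)$ holds. If $\Null_B(x)$ holds, then $x\in N$.
\end{lemma}

\begin{proof}
Let $n\in N$ with $|n|\leq B$. Erasing loops in $\fp(n)$, and moving the base point of each circuit to a vertex in $\G$, we write $n$ as a product of at most $B$ conjugates of elements of $\cR_B$. This gives the first assertion. The second holds because $\cR_B\subset N$.
\end{proof}

\begin{lemma}\label{cover}
Let $H\leq N$ be generated by at most $B$ conjugates of elements of $N$ of length at most $B$, and let $D=H\backslash T$. Then at most $B^2$ edges of $D$ lie on a circuit.

Let $\gamma$ be a closed path of $D$, based at the image of $1$, that crosses each edge at most $m$ times. Then the circuits erased from $\gamma$ have total length at most $mB^2$, and the projection of $\gamma$ to $X$ has an $mB^2$-small label.
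\end{lemma}

\begin{proof}
We have $\pi_1D=H$. For a generator $yny^{-1}$, the geodesic of $T$ from $y$ to $yn$ projects to a closed path of $D$, of length at most $B$, in the corresponding free homotopy class. These closed paths generate $H_1(D)$, which is the group of $1$-cycles of $D$. So every circuit is supported on their union, which has at most $B^2$ edges.

The path $\gamma$ crosses these edges at most $mB^2$ times in all. This bounds the total length of the erased circuits, hence their number and their individual lengths.
\end{proof}

\subsection{Canonical representatives.}

We use three facts from \cite{D1}, with the numbering of the arXiv version.

\begin{theo}[Dahmani \cite{D1}]\label{quoted}
Let $\G$ be as in Theorem \ref{main}. There are a subset $\cL\subset\tG$ and computable positive integers $\lambda,\mu,\kappa$ with the following properties.
\begin{enumerate}
\item If $w\in\cL$, every subpath of $\fp(w)$ whose ends are at distance $t$ in $X$ has length at most $\lambda t+\mu$.
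\item Let $\mathcal A\subset\G$ be finite, and consider $n$ relations of the form $a_1a_2a_3=1$ between elements of $\mathcal A$. One can lift every $a\in\mathcal A$ to an element $\tilde a\in\cL$ so that, for each of these relations, $\tilde a_1\tilde a_2\tilde a_3$ is conjugate to an element of length at most $\kappa n$.
\item One can decide whether a finite system of equations with parameters in $\tG$, with constraints of the form $x\in\cL\setminus N$ or $x\in P_k$, has a solution.
\end{enumerate}
\end{theo}

The set $\cL$ is the language of geometric elements of \cite[Section 2.4]{D1}, for which (1) is the local-to-global property of quasi-geodesics.

Assertion (2) comes from \cite[Theorem 3.3 and Proposition 3.4]{D1}. There, $\tilde a_j=l_jc_jl_{j+1}^{-1}$ with indices modulo $3$, so the product is conjugate to $c_1c_2c_3$. Either the lengths of the $c_j$ are bounded linearly in $n$, or the $c_j$ lie in a single $P_k$, and then $c_1c_2c_3\in P_k\cap N=\{1\}$.

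Assertion (3) is the theorem of V.~Diekert and M.~Lohrey \cite{DL}, in the form \cite[Theorem 5.2]{D1}. It applies since $\cL\setminus N$ is a generalized normalized regular language \cite[Corollary 2.8]{D1}, and so is the free factor $P_k$.

\section{Discs and Clusters}

In this section we fix a solution $s$ of $\Sigma$. The constants $B_0,B_1,B_2$ and the set $\cC$ below are computable from $\G$ and $\Sigma$, and do not depend on $s$. We choose once and for all a lift in $\tG$ of each parameter.

\subsection{Lifting the edges.}

\begin{lemma}\label{lift}
There is a constant $B_0$ such that the values $s(\omega)$ have lifts $w_\omega\in\tG$ with the following properties. If $\omega$ is an edge of $L_k$, then $w_\omega\in P_k$, and otherwise $w_\omega\in\cL$. The word of each equation of $\Sigma$, evaluated on the lifts, is $B_0$-small.
\end{lemma}

\begin{proof}
Let $\mathcal A$ consist of $1$, the parameters, the values of $s$, and their inverses. Apply Theorem \ref{quoted}(2) to the equations of $\Sigma$ and to the relations $a\cdot a^{-1}\cdot1=1$, for $a\in\mathcal A$. The number of these relations is bounded in terms of $\Sigma$. In this proof, small means $B$-small for a computable $B$ independent of $s$.

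By Theorem \ref{quoted}(1), $|\tilde 1|\leq\mu$. Hence $\tilde a\,\widetilde{a^{-1}}$ is small for every $a$. If $a\in P_k$, then $|\tilde a|\leq2\lambda+\mu$, so $\tilde a$ differs by a small element from $a$, viewed in the factor $P_k$ of $\tG$. Similarly, if $a$ is a parameter, $\tilde a$ differs by a small element from its chosen lift.

Set $w_\omega=s(\omega)\in P_k$ on the edges of $L_k$, and $w_\omega=\widetilde{s(\omega)}$ elsewhere. The word of an equation is obtained from the small element $\tilde a_1\tilde a_2\tilde a_3$ by multiplying each factor by a small element. It is therefore small.
\end{proof}

Put $m=\mu+2$. Each path $\fp(w_\omega)$ crosses each edge of $X$ at most $m$ times. Indeed, for $w_\omega\in\cL$ all the visits to a given vertex lie in a subpath of length at most $\mu$, and for $w_\omega\in P_k$ the whole path has length at most $2$.

\subsection{The discs of a triangle.}\label{discs}

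For a triangle $\tau=abc$, let $w(\tau)=w_{ab}w_{bc}w_{ac}^{-1}$. It is a product of at most $B_0$ conjugates of elements of $N$ of length at most $B_0$. Let $H_\tau$ be the subgroup generated by these conjugates, and let $D_\tau=H_\tau\backslash T$. If $\tau\subset L$, then $w(\tau)=1$, and we take $H_\tau$ trivial.

The broken geodesic of $T$ through $1$, $w_{ab}$, $w_{ab}w_{bc}$, $w(\tau)$ projects to a closed path $\gamma_\tau$ of $D_\tau$. Its image in $X$ crosses each edge at most $3m$ times, so the same is true of $\gamma_\tau$. By Lemma \ref{cover}, the circuits $\beta$ erased from $\gamma_\tau$ have total length at most $B_1=3mB_0^2$.

The image of $\beta$ in $X$ need not be a circuit. We erase loops again in this image, and move the base point of each resulting circuit to a vertex in $\G$. We obtain an identity in $\tG$,
\begin{equation}\label{fill}
w(\tau)=\prod_{d\in\cD(\tau)}u_d\,r_d\,u_d^{-1},\qquad r_d\in\cR_{B_1},
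\end{equation}
indexed by an ordered set $\cD(\tau)$ with at most $B_1$ elements. We call them the \emph{discs} of $\tau$. A triangle of $L$ has no disc.

Each disc $d$ comes from a circuit $\beta(d)$ of $D_\tau$, with stem $\alpha(d)$. By construction, $u_d$ is the label of the image of $\alpha(d)$ in $X$, followed by a path $\theta_d$ of length at most $B_1+1$. For each $\beta$, the image of $\beta$ in $X$ is, as a $1$-chain, the sum of the $\bar u_d[r_d]$ over the discs that come from $\beta$.

\subsection{The clusters of a tetrahedron.}

For a simplex $\sigma$ with first vertex $o$, let $\cD(\sigma)$ be the disjoint union of the $\cD(\tau)$ over the triangles $\tau\subset\sigma$. If $d$ is a disc of a triangle with first vertex $a$, its \emph{position} in $\sigma$ is
\[
U^\sigma_d=w_{oa}\,u_d\in\tG\qquad(w_{oo}=1),
\]
and we denote by $g^\sigma_d$ its image in $\G$. If $\sigma$ is a tetrahedron, we put $\epsilon_d=(-1)^i$ for $d\in\cD(\sigma_i)$.

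Call \emph{prefix} the label of an initial subpath, ending in $\G$, of some $\fp(r)$ with $r\in\cR_{B_1}$. Let $\cC\subset\tG$ be the finite set of products of at most $4B_1$ elements $xy^{-1}$, with $x$ and $y$ prefixes. Its elements have length at most $8B_1^2$.

\begin{prop}\label{tetra}
There is a constant $B_2$ such that, for each tetrahedron $\sigma$, the set $\cD(\sigma)$ has a partition whose classes $Q$ satisfy the following.
\begin{enumerate}
\item The $1$-chain $\sum_{d\in Q}\epsilon_d\,g^\sigma_d[r_d]$ is zero.
\item For all $d,d'\in Q$, there is $c\in\cC$ such that $(U^\sigma_d)^{-1}\,U^\sigma_{d'}\,c^{-1}$ is $B_2$-small.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\sigma=0123$, and omit the superscripts $\sigma$. Let
\[
H=\langle H_{012},\ H_{013},\ H_{023},\ w_{01}H_{123}w_{01}^{-1}\rangle,\qquad D=H\backslash T .
\]
Lemma \ref{cover} applies to $H$ with $B=4B_0$. For each face $\tau$ there is a map $D_\tau\to D$. It is induced by the identity of $T$ if $0\in\tau$, and by the translation by $w_{01}$ if $\tau=123$. We use these maps to view the paths $\gamma_\tau$, their erased circuits and their stems in $D$.

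For $i<j$, let $e_{ij}$ be the image in $D$ of the geodesic from $w_{0i}$ to $w_{0i}w_{ij}$. We claim that
\[
\gamma_{ijk}=e_{ij}\,e_{jk}\,e_{ik}^{-1}\quad\text{in }D.
\]
The first side of $\gamma_{ijk}$ is $e_{ij}$ by definition. In $T$, the second side is the translate of the geodesic defining $e_{jk}$ by $w_{0i}w_{ij}w_{0j}^{-1}$. The third is the reverse of the translate of the geodesic defining $e_{ik}$ by $w_{0i}\,w(ijk)\,w_{0i}^{-1}$. Both elements are in $H$, and the claim follows.

Consequently $\sum_i(-1)^i\gamma_{\sigma_i}=0$ as a $1$-chain of $D$. In other words, the signed sum of the images in $D$ of all the erased circuits is zero. Let $D'\subset D$ be the union of these images. It has at most $4B_1$ edges, and the signed sum vanishes on each of its components separately. Group the discs according to the component that contains $\beta(d)$. Projecting to $X$, we see that each group satisfies (1).

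Within a group, consider the equivalence relation generated by declaring $d$ and $d'$ equivalent when the circuits $g_d\,\fp(r_d)$ and $g_{d'}\,\fp(r_{d'})$ share an edge of $X$. Its classes are the sets $Q$. Distinct classes of one group involve disjoint sets of edges, so each class satisfies (1).

Let $d,d'\in Q$. They are joined by a chain of at most $4B_1$ discs, in which consecutive circuits share an edge, and therefore a vertex in $\G$. Hence $g_d^{-1}g_{d'}=\bar c$ for some $c\in\cC$. It remains to show that $U_{d'}c^{-1}U_d^{-1}$, which is conjugate to the element in (2), is small.

Let $\zeta_d$ be the path $\alpha(d)$ of $D$, preceded by $e_{01}$ if $d$ is a disc of $123$. It starts at the image of $1$ and ends on $\beta(d)$. The stem $\alpha(d)$ is a subsequence of a path whose image in $X$ crosses each edge at most $3m$ times. So $\zeta_d$ crosses each edge of $D$ at most $4m$ times. The same holds for $\zeta_{d'}$. Since $d$ and $d'$ are in the same group, an embedded path $\eta\subset D'$ joins the end of $\zeta_{d'}$ to the end of $\zeta_d$.

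Now project these paths to $X$, keeping their names. The element $U_{d'}c^{-1}U_d^{-1}$ is the label of the closed path
\[
\zeta_{d'}\,\big(\theta_{d'}\,\fp(c^{-1})\,\theta_d^{-1}\,\eta^{-1}\big)\,\zeta_{d'}^{-1}\ \cdot\ \zeta_{d'}\,\eta\,\zeta_d^{-1},
\]
where $\theta_{d'}$, $\fp(c^{-1})$ and $\theta_d$ are translated so that the concatenation makes sense. The path in brackets is closed, of length at most $2(B_1+1)+8B_1^2+4B_1$. The second factor comes from a closed path of $D$ that crosses each edge at most $8m+1$ times, so its label is $(8m+1)(4B_0)^2$-small by Lemma \ref{cover}. We take for $B_2$ the sum of these two bounds.
\end{proof}

\section{Lifting Homology Classes}

\subsection{Patterns and their systems.}

A \emph{pattern} $\pi$ consists of the following.
\begin{itemize}
\item For each triangle $\tau$ of $K$, a sequence $(r_d)_{d\in\cD(\tau)}$ of at most $B_1$ elements of $\cR_{B_1}$, which is empty if $\tau\subset L$.
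\item For each tetrahedron $\sigma$, a partition of $\cD(\sigma)$, and an element $c^\sigma_{dd'}\in\cC$ for each ordered pair of discs in the same class. For each class $Q$ and each $d\in Q$, we require
\begin{equation}\label{balance}
\sum_{d'\in Q}\epsilon_{d'}\,\overline{c^\sigma_{dd'}}\,[r_{d'}]=0 .
\end{equation}
\end{itemize}
There are finitely many patterns. They can be listed, because the word problem in $\G$ is solvable, so that \eqref{balance} can be checked.

Let $B=\max(B_0,B_2)$. To a pattern $\pi$ we associate a system $\cS(\pi)$ in $\tG$, in unknowns $w_\omega$ and $u_d$. The words $w(\tau)$ and $U^\sigma_d$ are defined by the same formulas as before, and the system consists of:
\begin{enumerate}
\item[(a)] the constraints $w_\omega\in P_k$ for the edges $\omega$ of $L_k$, and $w_\omega\in\cL\setminus N$ for the inequations $\omega\neq1$;
\item[(b)] the condition $\Null_B$ on the lifted word of each equation of $\Sigma$;
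\item[(c)] the equation \eqref{fill} for each triangle;
\item[(d)] the condition $\Null_B\big((U^\sigma_d)^{-1}U^\sigma_{d'}(c^\sigma_{dd'})^{-1}\big)$ for each tetrahedron $\sigma$ and each pair $d,d'$ in one of its classes.
\end{enumerate}

\begin{prop}\label{complete}
The satisfiability of $\cS(\pi)$ is decidable. A solution of $\cS(\pi)$ projects to a solution of $\Sigma$. Every solution of $\Sigma$ is the projection of a solution of some $\cS(\pi)$.
\end{prop}

\begin{proof}
The system is a finite disjunction of systems to which Theorem \ref{quoted}(3) applies. The second assertion follows from (a), (b) and Lemma \ref{null}. For the third, use the lifts of Lemma \ref{lift}, the discs of Section \ref{discs}, and the partitions and elements $c$ of Proposition \ref{tetra}. As $\bar c=(g^\sigma_d)^{-1}g^\sigma_{d'}$, assertion (1) of that proposition gives \eqref{balance}. Lemma \ref{null} gives (b) and (d).
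\end{proof}

\subsection{A model for relative homology.}

Let $C$ be the complex of oriented integral chains of the full simplex on the vertex set of $X$. It is acyclic, and contains the chains of $X$. For a vertex $v$, the cone operator is $v*[v_0,\dots,v_j]=[v,v_0,\dots,v_j]$, and $\partial(v*z)=z$ for every cycle $z$ of positive degree. Let $v_k$ be the cone vertex of $P_k$, and let $C'\subset C$ be spanned by the translates of the simplices with vertices in one of the sets $P_k\cup\{v_k\}$.

\begin{lemma}\label{model}
The complex of coinvariants $(C/C')_\G$ computes the homology and the cohomology of $(\G,\cP)$ in degrees at least two, with any trivial coefficients.
\end{lemma}

\begin{proof}
By fineness, two distinct vertices of $X$ are joined by finitely many geodesics. As $\G$ acts freely on edges, their common stabilizer is finite, hence trivial. It follows that simplices of positive dimension have trivial stabilizers, and that the cosets of two distinct cone vertices have at most one element in common.

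Let $E\subset C$ and $E'\subset C'$ be spanned by the simplices with all vertices in $\G$. Then $E$ is a free resolution of $\Z$ over $\Z\G$. In positive degrees, $E'$ is the direct sum of the complexes induced from the corresponding resolutions of the $P_k$. So $(E/E')_\G$ computes the homology and cohomology of $(\G,\cP)$ in degrees at least two.

The complexes $E$ and $C$ are both acyclic, and $C'$ is obtained from $E'$ by coning off acyclic subcomplexes. Thus $E/E'\to C/C'$ is a quasi-isomorphism between non-negative complexes of free $\Z\G$-modules, hence an equivariant homotopy equivalence.
\end{proof}

Let $h$ be a labeling. If $\sigma'$ is a face of $\sigma$, with first vertices $o'$ and $o$, put $t(\sigma,\sigma')=h_{oo'}$, where $h_{oo}=1$. Then $t(\sigma,\sigma')\,t(\sigma',\sigma'')=t(\sigma,\sigma'')$. The chain complex $C^h$ of the $\G$-cover of $K$ defined by $h$ is the free $\Z\G$-module on the simplices of $K$, with
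\[
\partial\sigma=\sum_i(-1)^i\,t(\sigma,\sigma_i)\,\sigma_i .
\]
The maps induced by $h$ in homology and cohomology come from the equivariant chain map $\varphi:C^h\to C$ given by $\varphi(a_0\dots a_j)=[1,h_{a_0a_1},\dots,h_{a_0a_j}]$.

\subsection{The pattern determines the induced maps.}

\begin{prop}\label{sound}
Let $\pi$ be a pattern. All the labelings obtained by projecting solutions of $\cS(\pi)$ induce the same maps $H_j(K,L;A)\to H_j(\G,\cP;A)$ and $H^j(\G,\cP;A)\to H^j(K,L;A)$, for all $j\geq2$ and all $A$.
\end{prop}

\begin{proof}
We first define the \emph{clusters} of a simplex $\sigma$ of dimension at least two. Those of a triangle are its discs, each taken alone. Those of a tetrahedron are the classes given by $\pi$. In higher dimension, they are the classes of the equivalence relation on $\cD(\sigma)$ generated by the partitions of the tetrahedra of $\sigma$. In all cases, a cluster of a face of $\sigma$ is contained in exactly one cluster of $\sigma$. We choose a disc $d(Q)$ in each cluster $Q$. All this depends only on $\pi$.

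Now take a solution of $\cS(\pi)$, with projection $h$. If $d$ is a disc of a face $\sigma'$ of $\sigma$, then $g^\sigma_d=t(\sigma,\sigma')\,g^{\sigma'}_d$. So the element $(g^\sigma_d)^{-1}g^\sigma_{d'}$ can be computed in any face that contains both discs. By (d), for two discs in the same cluster of a tetrahedron $\sigma'$, it equals $\overline{c^{\sigma'}_{dd'}}$. Multiplying along a chain of tetrahedra, we obtain:
\begin{equation}\label{rigid}
\text{if $d,d'$ are in the same cluster of $\sigma$, then $(g^\sigma_d)^{-1}g^\sigma_{d'}$ depends only on $\pi$.}
\end{equation}

We build an equivariant chain map $f:C^h\to C$. Send each vertex of $K$ to the vertex $1$, and each edge $ab$ to $[w_{ab}]$. In dimension at least two, we put $f(\sigma)=\sum_Qf(\sigma,Q)$, where the sum is over the clusters of $\sigma$, and the terms are defined by induction. For a triangle, let
\[
f(\tau,\{d\})=\bar u_d\,(1*[r_d]).
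\]
By (c), $\partial f(\tau)=\sum_d\bar u_d[r_d]=[w(\tau)]=f(\partial\tau)$. If $\dim\sigma\geq3$, let
\[
z(\sigma,Q)=\sum_i(-1)^i\sum_{Q'\subset Q}t(\sigma,\sigma_i)\,f(\sigma_i,Q'),\qquad f(\sigma,Q)=g^\sigma_{d(Q)}*z(\sigma,Q),
\]
where $Q'$ ranges over the clusters of $\sigma_i$ contained in $Q$.

Let us check that $z(\sigma,Q)$ is a cycle. If $\sigma$ is a tetrahedron, its boundary is $\sum_{d\in Q}\epsilon_d\,g^\sigma_d[r_d]$, which vanishes by (d) and \eqref{balance}. If $\dim\sigma\geq4$, we have $\partial f(\sigma_i,Q')=z(\sigma_i,Q')$ by induction. So $\partial z(\sigma,Q)$ is a signed sum of terms $t(\sigma,\sigma'')f(\sigma'',Q'')$, where $\sigma''$ has codimension two and $Q''\subset Q$ is a cluster of $\sigma''$. Each of the two facets containing $\sigma''$ has exactly one cluster containing $Q''$, and this cluster lies in $Q$. Thus each term occurs twice, with opposite signs.

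Hence $\partial f(\sigma,Q)=z(\sigma,Q)$. Summing over $Q$ gives $\partial f(\sigma)=f(\partial\sigma)$, and $f$ is a chain map.

By \eqref{rigid} and induction on the dimension, the chain $(g^\sigma_{d(Q)})^{-1}f(\sigma,Q)$ depends only on $\pi$. Therefore, for $\dim\sigma\geq2$, the image of $f(\sigma)$ in the coinvariants $C_\G$ depends only on $\pi$.

It remains to compare $f$ with $\varphi$. They agree on vertices. On a simplex of $L_k$, both take values in the chains with vertices in $P_k\cup\{v_k\}$. For $f$ this holds on edges by (a), and $f$ vanishes on the higher simplices of $L$, which have no discs. Define an equivariant chain homotopy $\Psi$ by $\Psi=0$ on vertices, and inductively by
\[
\Psi(\sigma)=1*\big(f(\sigma)-\varphi(\sigma)-\Psi(\partial\sigma)\big).
\]
Since $t(\sigma,\sigma')\in P_k$ for $\sigma\subset L_k$, the homotopy also sends the simplices of $L_k$ to chains with vertices in $P_k\cup\{v_k\}$. So $f$ and $\varphi$ induce homotopic chain maps $C_*(K,L)\to(C/C')_\G$. The first depends only on $\pi$ in degrees at least two, and Lemma \ref{model} concludes the proof.
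\end{proof}

\section{Results, and Limits}

\paragraph{Proof of Theorem \ref{main}.}
List the patterns, and decide for each $\pi$ whether $\cS(\pi)$ is satisfiable. If it is, find a solution by enumeration, and put the corresponding labeling in the list. By Proposition \ref{complete}, the list consists of $\Sigma$-labelings, and every $\Sigma$-labeling comes from a solution of some $\cS(\pi)$. By Proposition \ref{sound}, it induces the same maps as the labeling listed for $\pi$. \hfill$\square$

\paragraph{Proof of Corollary \ref{degree}.}
Let $W$ be admissible of dimension $n$, and let $\G=\pi_1W$. This group is torsion-free, as $W$ is aspherical. The cover of $W$ associated to $P_k$ is a non-compact aspherical $n$-manifold, so $H_n(P_k;\Z)=0$. Therefore $H_n(W;\Z)\to H_n(\G,\cP;\Z)$ is injective.

Given a finite complex $K$, apply Theorem \ref{main} with $L$ empty. Each labeling in the list can be realized by a simplicial map from a subdivision of $K$ to $W$. Indeed, the extension over each simplex exists, by the relations of the labeling and by asphericity, and it can be found by exhaustive search. We thus compute
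\begin{equation}\label{list}
\text{the finite set of all morphisms $H_n(K;\Z)\to H_n(W;\Z)$ induced by maps $K\to W$.}
\end{equation}
Taking $K=M$ gives the set of degrees.

If $W$ is the compact core of a finite volume hyperbolic manifold, then $\G$ is hyperbolic relative to its cusp subgroups, and $(W,\partial W)$ is a classifying pair for $(\G,\cP)$. The cusp subgroups are virtually abelian, so their existential theories are decidable \cite[Lemma 5.4]{D1}. We argue as above, for each of the finitely many ways to distribute the components of $\partial M$ among $L_1,\dots,L_q$.

Finally let $W=W_1\times\dots\times W_p\times(S^1)^\ell$, where $W_i$ is admissible with orientation class $\omega_i$. A map $M\to W$ is given by maps $f_i:M\to W_i$ and arbitrary classes $a_1,\dots,a_\ell\in H^1(M;\Z)$. With the appropriate orientation, its degree is
\[
\langle f_1^*\omega_1\cup\dots\cup f_p^*\omega_p\cup a_1\cup\dots\cup a_\ell,\,[M]\rangle .
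\]
By \eqref{list}, the real classes $f_i^*\omega_i$ range over computable finite sets. This settles the case $\ell=0$.

If $\ell\geq1$, we obtain finitely many integral multilinear forms on $H^1(M;\Z)$. The values of such a form are exactly the multiples of the greatest common divisor of its coefficients. To see this, assume that this divisor is $1$, and view the form as a linear map sending $a_1$ to a form in $a_2,\dots,a_\ell$. By the Smith normal form, some $a_1$ has a primitive image. By induction on $\ell$ the form takes the value $1$, hence every value. \hfill$\square$

\paragraph{Proof of Corollary \ref{volume}.}
Let $W$ be admissible of dimension $n$, and let $v\geq1$. Suppose that $W$ has an integral fundamental cycle of norm at most $v$. Its singular simplices and their iterated faces form a $\Delta$-complex $K$ with at most $2^{n+1}v$ simplices. This complex carries an $n$-cycle $z$ of norm at most $v$, and a map to $W$ sending $[z]$ to $[W]$. Conversely, any such map pushes $z$ to a fundamental cycle of norm at most $v$.

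There are finitely many such pairs $(K,z)$, and the second barycentric subdivision of $K$ is simplicial. For each pair, \eqref{list} tells whether the map exists. We increase $v$ until one does. \hfill$\square$

\medskip

We end with the two restrictions in Theorem \ref{main}.

\begin{prop}\label{sharp}
Consider the problem of deciding, given $K$, $\Sigma$ and finitely many classes in $H_j(K;\Z)$, whether some $\Sigma$-labeling sends all these classes to $0\in H_j(\G;\Z)$. It is undecidable for $j=1$ and $\G$ free of rank two, and for $j=2$ and $\G=\Z^2*\Z$.
\end{prop}

\begin{proof}
For $j=1$, this is the problem of equations with abelianization constraints. It is undecidable in every hyperbolic group whose abelianization has rank at least two \cite{CG}.

For $j=2$, let $(a,b)$ be a basis of the factor $\Z^2$. The equation $[x,a]=1$ says that $x\in\Z^2$. A torus whose generating loops are labeled by $x=(x_1,x_2)$ and $y=(y_1,y_2)$ has image
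\[
\det(x,y)=x_1y_2-x_2y_1\in\Z=H_2(\G;\Z).
\]
In particular $\det(x,b)=x_1$, $\det(a,x)=x_2$ and $\det(a,b)=1$. Taking for $K$ a disjoint union of tori, we can impose any finite family of integral linear relations between such determinants. These express addition, and also multiplication, since $\det(x,y)=x_1y_2$ when $x_2=0$. So Hilbert's tenth problem reduces to our problem.
\end{proof}

\end{document}
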